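# A short proof of the dimension bounds in a branched transport model for type-I superconductors, and the exponent 8/5

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Philippis, Goldman and Ruffini proved that, in a branched transport model for type-I superconductors, an energy bound near the boundary gives two-sided bounds on the Hausdorff dimension of the boundary measure. We give a short proof of their theorem directly from the definitions. It uses no structure theory of minimizers, no optimal transport and no potential theory. In a separate section we show by random sampling that the energy bound always holds with the optimal exponent 3/7. The boundary measure therefore has dimension 8/5, as conjectured by Conti, Otto and Serfaty.

## 1. Setting and results

Let $Q=\mathbb R^2/\mathbb Z^2$ and $T,\lambda>0$. For a measure $\nu$ on $Q$ with Fourier coefficients $\hat\nu(k)$, put
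$$\|\nu\|^2=\sum_{k\in\mathbb Z^2\setminus\{0\}}\frac{|\hat\nu(k)|^2}{|k|}.$$
For a probability measure this is $\|\nu-1\|_{H^{-1/2}}^2$. For a purely atomic $\nu\ge0$, put $p(\nu)=\sum_x\nu(\{x\})^{1/2}$.

A *flow* is a weakly continuous curve $(\mu_t)_{|t|\le T}$ of probability measures on $Q$, purely atomic for a.e. $t$, together with a velocity $v\in L^2(d\mu_t\,dt)$ such that $\partial_t\mu+\nabla\cdot(v\mu)=0$. Equivalently,
$$\int\zeta\,d\mu_b-\int\zeta\,d\mu_a=\int_a^b\!\!\int\nabla\zeta\cdot v_t\,d\mu_t\,dt\qquad(\zeta\in C^1(Q),\ a<b).\tag{1}$$
The perimeter, kinetic energy and internal energy in the top layer of thickness $\varepsilon$ are
$$P(\varepsilon)=\int_{T-\varepsilon}^Tp(\mu_t)\,dt,\qquad K(\varepsilon)=\int_{T-\varepsilon}^T\int|v_t|^2\,d\mu_t\,dt,\qquad I(\varepsilon)=P(\varepsilon)+K(\varepsilon).$$
A *minimizer* is a flow attaining the (finite) minimum of
$$\mathcal E=I(2T)+\lambda\|\mu_{-T}\|^2+\lambda\|\mu_T\|^2 .$$
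This is the model of [DGR]. There the velocity is eliminated by minimizing over it; we keep the optimal velocity as part of the data.

We write $\sigma=\mu_T$. With $A$ ranging over Borel sets,
$$\underline{\dim}\,\sigma=\inf\{\dim_HA:\sigma(A)>0\},\qquad\overline{\dim}\,\sigma=\inf\{\dim_HA:\sigma(A)=1\}.$$

**Theorem 1** ([DGR, Theorem 1.1]). *Let $\mu$ be a minimizer, and let $\beta\in(0,1)$ satisfy $\limsup_{\varepsilon\to0}\varepsilon^{-\beta}I(\varepsilon)<\infty$. Then*
$$f:=\frac{1+3\beta}{1+\beta}\ \le\ \underline{\dim}\,\sigma\ \le\ \overline{\dim}\,\sigma\ \le\ \frac{4(1-\beta)}{1+\beta}=:g.$$

The statement in [DGR] also assumes $\mu_{-t}=\mu_t$, which we do not need.

**Theorem 2.** *Every minimizer satisfies $\limsup_{\varepsilon\to0}\varepsilon^{-3/7}I(\varepsilon)<\infty$. Consequently $\underline{\dim}\,\mu_{\pm T}=\overline{\dim}\,\mu_{\pm T}=8/5$.*

The exponent $3/7$ is optimal, because $f>g$ for $\beta>3/7$.

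### Previous work

Conti, Goldman, Otto and Serfaty [CGOS] derived the internal energy from the Ginzburg–Landau functional. The value $8/5$ was conjectured by Conti, Otto and Serfaty, as reported in [DGR].

De Philippis, Goldman and Ruffini [DGR] proved Theorem 1 and verified its hypothesis for $\beta=1/3$, which gives $\underline{\dim}\,\sigma\ge3/2$. Cosenza, Goldman and Koser [CGK] extended their argument to other dimensions and Sobolev exponents. They also proved the analogue of the conjecture with one horizontal variable, assuming Ahlfors regularity of $\sigma$. Cosenza, Goldman and Otto [CGO] address the sharp upper bound $8/5$. As far as I know their result also assumes Ahlfors regularity; I have not consulted its full text. I know of no essentially different proof of Theorem 1 and no earlier proof of Theorem 2.

### What is new

Sections 2 and 3 contain the entire proof of Theorem 1.

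* **Upper bound.** The proof in [DGR] uses a Frostman-type description of $\overline{\dim}$ (their Lemma 2.18), subsystems (Proposition 2.6), the no-loop property (Lemma 2.7), the Benamou–Brenier formula and a quantization inequality. We replace all of these by one test function in (1).
* **Lower bound.** We keep the idea of [DGR] of averaging sheared copies of the minimizer. Their proof also uses the graph structure of minimizers (Proposition 2.9), a multiscale description of Sobolev norms (Proposition 2.13), Riesz capacities (Lemma 2.15) and Fourier asymptotics of truncated Riesz kernels (Lemma 2.17). We instead bound the mass of a union of balls by one application of the Cauchy–Schwarz inequality.

Theorem 2 is an additional result. It is proved in Section 4 and plays no part in the proof of Theorem 1.

Constants $C$ may depend on $\mu,T,\lambda$ and on fixed exponents. We write $|U|$ for Lebesgue measure and $\nu^h$ for the translate of a measure or function $\nu$ by $h\in\mathbb R^2$.

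## 2. Proof of Theorem 1: the upper bound

Shortly before time $T$, most of the mass sits on a few heavy atoms, and it cannot move far from them afterwards.

Fix $\delta\in(0,1)$. For small $r>0$ let $\varepsilon=r^{2/(1+\beta)}$. The hypothesis gives
$$P(\varepsilon)/\varepsilon\le Cr^{-g/2},\qquad \varepsilon K(\varepsilon)\le Cr^2 .$$
Choose $t\in(T-\varepsilon,T)$ such that $\mu_t$ is purely atomic and $p(\mu_t)\le Cr^{-g/2}$. Let $S$ be the set of atoms of $\mu_t$ of mass at least $r^{g+2\delta}$. Then
$$\#S\le r^{-g-2\delta},\qquad\mu_t(Q\setminus S)\le r^{g/2+\delta}\,p(\mu_t)\le Cr^\delta .$$

Let $U_r$ be the union of the open balls of radius $r^{1-\delta}$ centred on $S$. Take $\zeta\in C^1(Q;[0,1])$ with $\zeta=0$ on $S$, $\zeta=1$ outside $U_r$, and $|\nabla\zeta|\le2r^{\delta-1}$. By (1) and Cauchy–Schwarz,
$$\sigma(Q\setminus U_r)\le\int\zeta\,d\sigma\le\mu_t(Q\setminus S)+2r^{\delta-1}\big(\varepsilon K(\varepsilon)\big)^{1/2}\le Cr^\delta .$$
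Hence $A=\bigcap_N\bigcup_{n\ge N}U_{2^{-n}}$ has $\sigma(A)=1$. If $\alpha(1-\delta)>g+2\delta$, the balls defining $A$ give
$$\mathcal H^\alpha(A)\le C\lim_{N\to\infty}\sum_{n\ge N}2^{n(g+2\delta)}\,2^{-n\alpha(1-\delta)}=0 .$$
Thus $\overline{\dim}\,\sigma\le(g+2\delta)/(1-\delta)$. Let $\delta\to0$. ∎

## 3. Proof of Theorem 1: the lower bound

**Step 1: $\sigma$ is close to its translates.** Let $h\in\mathbb R^2$, $0<\varepsilon<T$ and $a(t)=(t-T+\varepsilon)_+/\varepsilon$. Translating $\mu_t$ by $a(t)h$ gives a flow $\mu^*$. This preserves the perimeter and adds $h/\varepsilon$ to the velocity in the top layer. So its energy there satisfies
$$I^*(\varepsilon)\le2I(\varepsilon)+2|h|^2/\varepsilon .$$

The flow $\frac12(\mu+\mu^*)$, with momentum $\frac12(v\mu+v^*\mu^*)$, agrees with $\mu$ up to time $T-\varepsilon$ and ends at $\frac12(\sigma+\sigma^h)$. By subadditivity of the square root and convexity of the kinetic energy, its energy in the top layer is at most $I(\varepsilon)+I^*(\varepsilon)$. Since $\|\sigma^h\|=\|\sigma\|<\infty$, the parallelogram law and minimality give
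$$\frac\lambda4\|\sigma-\sigma^h\|^2=\lambda\|\sigma\|^2-\lambda\Big\|\frac{\sigma+\sigma^h}2\Big\|^2\le 2I(\varepsilon)+\frac{2|h|^2}\varepsilon .$$
For small $h\neq0$ take $\varepsilon=|h|^{2/(1+\beta)}$, and otherwise use $\|\sigma-\sigma^h\|\le2\|\sigma\|$. As $2\beta/(1+\beta)=f-1$, we obtain
$$\|\sigma-\sigma^h\|^2\le C\min(1,|h|)^{f-1}\qquad(h\in\mathbb R^2).\tag{2}$$

**Step 2: the mass of an open set.** Let $u$ be the indicator function of an open set $U\subset Q$. Then
$$\sigma(U)\le|U|+\sum_{k\ne0}|\hat u(k)|\,|\hat\sigma(k)| .$$
Indeed, the right side bounds $\int u*\rho\,d\sigma$ for every standard mollifier $\rho$, because $|\hat\rho|\le1$. As $\rho$ concentrates, $u*\rho\to1$ on $U$, and Fatou's lemma applies.

By rotation and scaling, there is $c\in(0,\infty)$ such that, for all $k\ne0$,
$$1=c\int_{\mathbb R^2}\frac{|1-e^{2\pi ik\cdot h}|^2}{|k|^{1/2}}\,\frac{dh}{|h|^{5/2}} .$$
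Insert this in each term of the sum. Give one factor $|1-e^{2\pi ik\cdot h}|$ to $\hat u(k)$, and the other, together with $|k|^{-1/2}$, to $\hat\sigma(k)$. Cauchy–Schwarz in $k$ and Parseval's identity yield
$$\sigma(U)\le|U|+c\int_{\mathbb R^2}\|u-u^h\|_{L^2(Q)}\,\|\sigma-\sigma^h\|\,\frac{dh}{|h|^{5/2}} .\tag{3}$$

**Step 3: unions of balls.** Note that $1<f<2$, and fix $\alpha\in(1,f)$. Let $U$ be a countable union of open balls of radii $r_i\le1$, and put $H=\sum_ir_i^\alpha$. Then $|U|\le\pi H$. A ball of radius $r$ and its translate by $h$ differ by a set of area at most $Cr\min(r,|h|)$, so
$$\|u-u^h\|_{L^2}^2\le C\sum_ir_i\min(r_i,|h|)\le CH|h|^{2-\alpha}.$$
By (2) and (3),
$$\sigma(U)\le\pi H+CH^{1/2}\int_{\mathbb R^2}\frac{\min(1,|h|)^{(f-1)/2}}{|h|^{(3+\alpha)/2}}\,dh .$$
The integral converges at $0$ because $\alpha<f$, and at infinity because $\alpha>1$.

A set of Hausdorff dimension less than $\alpha$ is covered by such sets $U$ with $H$ arbitrarily small, so it is $\sigma$-null. Letting $\alpha\uparrow f$ gives $\underline{\dim}\,\sigma\ge f$. The inequality $\underline{\dim}\,\sigma\le\overline{\dim}\,\sigma$ holds by definition, so Theorem 1 is proved. ∎

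## 4. Proof of Theorem 2

We cut the mass at time $T-\varepsilon$ into small pieces and let each piece follow one random trajectory of the minimizer. This removes the branching in the top layer and preserves the expected kinetic energy. We then spread each piece along a small fixed tree to make the boundary energy finite.

The sampling step is a form of Maurey's empirical method [P]. The tree is the usual self-similar one (compare [CGOS, Proposition 5.2]). The scales are those of the heuristics in [DGR, Section 3.1].

### 4.1 Flows and random paths

Let $X$ be a random absolutely continuous path in $Q$ with $\mathbb E\int|\dot X|^2dt<\infty$. The laws of $X(t)$ satisfy (1) with $v_t(x)=\mathbb E[\dot X(t)\mid X(t)=x]$. By Jensen's inequality, their kinetic energy is at most $\mathbb E\int|\dot X|^2dt$.

The converse is the only external result we use.

**Superposition principle** [AGS, Theorem 8.2.1]. *Let $(\mu_t)_{a\le t\le b}$ be a weakly continuous curve of probability measures solving the continuity equation with a Borel field $v\in L^2(d\mu_t\,dt)$. Then there is a random absolutely continuous path $X$ such that $X(t)$ has law $\mu_t$ for every $t$ and, almost surely, $\dot X(t)=v_t(X(t))$ for a.e. $t$.*

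In particular, $\mathbb E\int|\dot X|^2dt$ equals the kinetic energy. The reference treats $\mathbb R^n$. It applies to $Q$ through the isometric embedding of $Q$ in $\mathbb R^4$ as a product of two circles.

### 4.2 A fixed tree

Let $\xi_1,\xi_2,\dots$ be independent and uniform on $\{-1,1\}^2$, and set
$$Z(s)=\sum_{n\ge1}2^{-n}\big(1-3^n(1-s)\big)_+\,\xi_n,\qquad0\le s\le1 .$$
This path is absolutely continuous, $Z(0)=0$, $\mathbb E\dot Z=0$, and $Z(1)$ is uniform on $[-1,1]^2$.

The $n$-th term is nonzero during a time $3^{-n}$. When exactly $N$ terms are nonzero, $Z(s)$ takes at most $4^N$ values. Cauchy–Schwarz then gives $p(\operatorname{law}Z(s))\le2^N=1+\sum_{n=1}^N2^{n-1}$. Therefore
$$\int_0^1p(\operatorname{law}Z(s))\,ds\le1+\sum_{n\ge1}\frac{2^{n-1}}{3^n}=2,\qquad\mathbb E\int_0^1|\dot Z|^2ds=2\sum_{n\ge1}\Big(\frac34\Big)^n=6.\tag{4}$$

### 4.3 The random competitor

Fix $\varepsilon_0=\min(T/2,1/4)$. Let $\varepsilon<\varepsilon_0$ be such that $\mu_{T-\varepsilon}$ is purely atomic and $p(\mu_{T-\varepsilon})=P'(\varepsilon)<\infty$. Almost every $\varepsilon$ qualifies. Put
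$$m=\varepsilon^{8/7},\qquad r=\varepsilon^{5/7}<\tfrac12 .$$
Cut each atom of $\mu_{T-\varepsilon}$ into pieces of mass $m$ and at most one smaller piece. There are at most $1/m$ pieces of mass $m$ in total, so
$$\mu_{T-\varepsilon}=\sum_jm_j\delta_{x_j},\qquad0<m_j\le m,\qquad\sum_jm_j^{1/2}\le P'(\varepsilon)+m^{-1/2}.\tag{5}$$

Let $X$ represent $\mu$ on $[T-\varepsilon,T]$ by the superposition principle. Draw independent paths $\gamma_j$, where $\gamma_j$ has the law of $X$ conditioned on $X(T-\varepsilon)=x_j$. Put
$$K_\gamma=\sum_jm_j\int_{T-\varepsilon}^T|\dot\gamma_j|^2dt,\qquad\nu=\sum_jm_j\delta_{\gamma_j(T)} .$$
Since $\sum_jm_j\operatorname{law}(\gamma_j)=\operatorname{law}(X)$, the means of $K_\gamma$ and $\hat\nu(k)$ are $K(\varepsilon)$ and $\hat\sigma(k)$. By independence, the variance of $\hat\nu(k)$ is at most $\sum_jm_j^2\le m$. Thus
$$\mathbb EK_\gamma=K(\varepsilon),\qquad\mathbb E|\hat\nu(k)|^2\le|\hat\sigma(k)|^2+m.\tag{6}$$

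Now fix a realization of $(\gamma_j)$ with $K_\gamma<\infty$. Let $J$ be a random index, independent of $Z$, with $\mathbb P(J=j)=m_j$. For $t\in[T-\varepsilon,T]$, replace $\mu_t$ by the law, with respect to $(J,Z)$, of
$$\gamma_J(t)+rZ\Big(\frac{t-T+\varepsilon}{\varepsilon}\Big)\in Q .$$
These measures start at $\mu_{T-\varepsilon}$ and are purely atomic for $t<T$, so we obtain a flow. It has the following properties.

* Its perimeter in the top layer is at most $2\varepsilon\sum_jm_j^{1/2}$, by (4) and subadditivity of the square root.
* Its kinetic energy in the top layer is at most $K_\gamma+6r^2/\varepsilon$, by (4). The cross term vanishes because $\mathbb E\dot Z=0$ and $Z$ is independent of $J$.
* Its trace at time $T$ is $\nu*\kappa$, where $\kappa$ is the uniform probability density on $[-r,r]^2$.

Minimality of $\mu$ therefore gives, for almost every realization,
$$P(\varepsilon)+K(\varepsilon)+\lambda\|\sigma\|^2\le2\varepsilon\sum_jm_j^{1/2}+K_\gamma+\frac{6r^2}\varepsilon+\lambda\|\nu*\kappa\|^2.\tag{7}$$

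By (6) and $|\hat\kappa|\le1$, we have $\mathbb E\|\nu*\kappa\|^2\le\|\sigma\|^2+m\|\kappa\|^2$. Moreover,
$$\|\kappa\|^2\le\sum_{0<|k|\le1/r}\frac1{|k|}+r\|\kappa\|_{L^2}^2\le\frac Cr .$$
Take expectations in (7). The finite terms $K(\varepsilon)$ and $\lambda\|\sigma\|^2$ cancel, and (5) leaves
$$P(\varepsilon)-2\varepsilon P'(\varepsilon)\le2\varepsilon m^{-1/2}+\frac{6r^2}\varepsilon+C\frac mr\le C\varepsilon^{3/7}.\tag{8}$$

### 4.4 Conclusion

The function $P$ is absolutely continuous. By (8), for a.e. $\varepsilon<\varepsilon_0$,
$$-\big(\varepsilon^{-1/2}P(\varepsilon)\big)'\le C\varepsilon^{-15/14}.$$
Integrating from $\varepsilon$ to $\varepsilon_0$ gives $\varepsilon^{-1/2}P(\varepsilon)\le\varepsilon_0^{-1/2}P(\varepsilon_0)+C\varepsilon^{-1/14}$. Hence $P(\varepsilon)\le C\varepsilon^{3/7}$ for all $\varepsilon<\varepsilon_0$.

To bound $K$ we reparametrize time, as in the equipartition argument of [DGR, Proposition 2.11]. Dilating a time interval by a factor $\theta$ multiplies its perimeter by $\theta$ and its kinetic energy by $1/\theta$. Stretch $[T-\varepsilon,T]$ affinely onto $[T-2\varepsilon,T]$, and compress $[-T,T-\varepsilon]$ affinely onto $[-T,T-2\varepsilon]$. The traces at $\pm T$ do not change, and the compression has $1\le1/\theta\le1+\varepsilon/T$. By minimality,
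$$0\le P(\varepsilon)-\frac12K(\varepsilon)+\frac\varepsilon TK(2T).$$
Hence $I(\varepsilon)\le C\varepsilon^{3/7}$ for all $\varepsilon<\varepsilon_0$.

For $\beta=3/7$ we have $f=g=8/5$, so Theorem 1 gives the dimension of $\mu_T$. Reversing time gives the same result for $\mu_{-T}$. ∎
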